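# The round complexity of collective coin flipping and leader election

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how many rounds $n$ players need to flip a coin or elect a leader in the full-information model when a constant fraction of them is corrupt. With messages of unrestricted length the answer is $\log^* n\pm O(1)$. Previously only one-round protocols had been ruled out. With one-bit messages the answer is $\Theta(\log\log n)$, where the previous bounds were $\log^*n-O(1)$ and $O(\log n)$. For every message length $b$ the answer is $\Theta(\log^*n+\log\log n/\log 2b)$. The lower bounds use the method of global hypercontractivity.

## 1. Introduction

### The model

We work in the full-information model of Ben-Or and Linial [BL]. Let $(\Omega,\mu)$ be a finite probability space with full support. A *$k$-round protocol* is a function $\Pi$ on $(\Omega^n)^k$, whose value is called the outcome.

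A coalition $B\subseteq[n]$ is fixed in advance. In each round, the players outside $B$ broadcast fresh independent samples from $\mu$. The players in $B$ then choose their messages, knowing everything broadcast so far. Let $V_B(\Pi,c)$ be the largest probability with which $B$ can make the outcome equal to $c$. It is increasing in $B$.

A *$b$-bit protocol* has $\Omega=\{0,1\}^b$ with the uniform measure. An *unrestricted* protocol may use any $(\Omega,\mu)$. This covers message distributions that depend on the player and on the past: take $\Omega$ to be the product of all of them.

A coin-flipping protocol has outcomes in $\{0,1\}$. It is *$(\eta,\varepsilon)$-resilient* if $V_B(\Pi,c)<1-\varepsilon$ for both $c$ and all $|B|\le\eta n$. A leader election protocol has outcomes in $[n]$. It is $(\eta,\varepsilon)$-resilient if no such $B$ can make the outcome lie in $B$ with probability at least $1-\varepsilon$. Resilience requires an honest majority [Sa].

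### Previous results

Chattopadhyay, Gurumukhani, Ringach and Servedio [CGRS] describe the optimal number of rounds for constant $\eta$ as arguably the most important open problem in the area.

*Unrestricted messages.* Russell and Zuckerman [RZ] and Feige [Fe] gave protocols with $\log^*n+O(1)$ rounds. The impossibility of one round was a conjecture of Friedgut, proved in 2026 by Chattopadhyay and Gurumukhani [CG]. Their coalition size $O(n/\sqrt{\log n})$ was improved to $O(n/\log n)$ in [Fr]. To our knowledge, two rounds had not been ruled out.

*Short messages.* The best one-bit protocols use $O(\log n)$ rounds (see [Fe, CGRS]). Russell, Saks and Zuckerman [RSZ] proved that $(\frac12-o(1))\log^*n$ rounds are necessary. Filmus, Hambardzumyan, Hatami, Hatami and Zuckerman [FHHHZ] proved $\Omega(\log^* n)$ for biased bits. The best lower bound was $\log^*n-O(1)$, which holds when messages in round $i$ have at most $(\log^{(i)}n)^{0.99}$ bits [CGRS].

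### New results

For either task, let $r_\infty(n)$ be the least number of rounds of an unrestricted $(\eta,\varepsilon)$-resilient protocol. Let $r_b(n)$ be the same quantity for $b$-bit protocols.

**Theorem 1.** *For every $\eta\in(0,1/2)$ there is $\varepsilon_0>0$ such that, for every fixed $\varepsilon\in(0,\varepsilon_0]$ and for both tasks,*
$$r_\infty(n)=\log^*n\pm O(1),\qquad r_b(n)=\Theta\Big(\log^*n+\frac{\log\log n}{\log 2b}\Big).$$
*The implied constants depend only on $\eta$ and $\varepsilon$, and $b$ may depend on $n$. In particular, $r_1(n)=\Theta(\log\log n)$. The lower bounds hold for all fixed $\eta,\varepsilon\in(0,1/2)$.*

The upper bound on $r_\infty$ is that of [RZ, Fe]. The lower bound on $r_\infty$ and both bounds on $r_b$ are new. Our protocols are obtained by the probabilistic method and are not explicit.

The main tool is a one-round theorem for functions with many values. Over large alphabets the coalition cannot choose which value to force, so the usual reduction to two values fails (see [FHHHZ]). Let $R_p\subseteq[n]$ contain each player independently with probability $p$.

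**Theorem 2.** *There is an absolute constant $C$ with the following property. Let $p,\varepsilon\in(0,1/2]$ and $m\ge2$. Let $f$ be a function with at most $m$ values on any finite product space $(\Omega^n,\mu^n)$. Then there are a value $c$ and a set $H\subseteq[n]$ with*
$$|H|\le m^{C\ln(1/p)/(p\varepsilon)},\qquad \mathbb E\,V_{H\cup R_p}(f,c)\ge1-\varepsilon .$$

For short messages we show that even extremely unlikely events can be forced.

**Theorem 3.** *For every $\eta\in(0,1/2)$ there is $a>0$ such that the following holds for large $n$. If $F\subseteq\{0,1\}^n$ has density at least $\exp(-n^a)$, then some coalition of at most $\eta n$ players forces the input into $F$ with probability at least $1-2n^{-a}$.*

Bourgain, Kahn and Kalai [BKK] showed that sets of density $n^{-C}$ can be forced with probability $0.9$ by $(\frac12-\delta(C))n$ players. They also gave sets of density $\exp(-n^{1-a'})$ that $\eta n$ players cannot force. They asked whether some set of polynomially small density resists all coalitions of size $0.1n$. Theorem 3 answers this negatively and shows that the critical density is $\exp(-n^{\Theta(1)})$.

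### Method and credit

The key idea comes from Keller, Lifshitz and Marcus [KLM], who build on Keevash, Lifshitz, Long and Minzer [KLLM]. One passes to a restriction that is extremal after an exponential penalty for its size. The restricted function is then *global*, and global functions satisfy hypercontractivity with no dependence on the alphabet.

We apply this idea to the number of outcomes that a random coalition can reach. One restriction then makes the reachability indicators of all outcomes global at once. For short messages, we instead choose a function that is nearly extremal for the hypercontractive inequality itself.

We also use several older ideas:

- Splitting the coalition into a random part and a small special part comes from [RSZ, CGRS].
- Choosing a point with small derivative on a path of measures is a standard device, used for coalitions in [Fr].
- Lemma 4 follows the argument of [KKL], as adapted to global functions in [KLLM].
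- Our protocols combine random CNFs as in [BKK] with sampled committees as in [RZ].

## 2. Preliminaries

Iterated logarithms and $\log^*$ are to base 2.

**Operators.** On a finite product probability space, let $E_i$ average over coordinate $i$. Put $L_i=\mathrm{id}-E_i$ and $L_S=\prod_{i\in S}L_i$. Write $g=\sum_S g^{=S}$ for the orthogonal Efron–Stein decomposition, and $g^{\le d}=\sum_{|S|\le d}g^{=S}$. Set
$$T_\rho g=\sum_S\rho^{|S|}g^{=S},\qquad I(g)=\sum_i\|L_ig\|_2^2=\sum_S|S|\,\|g^{=S}\|_2^2 .$$
The derivative $D_{S,w}g$ is $L_Sg$ with the coordinates in $S$ fixed to $w$. By orthogonality in the remaining coordinates,
$$\|D_{S,w}g\|_2^2=\sum_{U\supseteq S}\|g^{=U}(w,\cdot)\|_2^2.\tag{1}$$

We use two known inequalities.

**Fact A** ([KLM, Corollary 4.7], with $r=1$ and $q=4$). On any finite product space, if $\|D_{S,w}g\|_2\le\gamma$ for all $S$ (including $\emptyset$) and all $w$, then $\|T_{1/17}g\|_4^4\le\gamma^2\|g\|_2^2$.

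**Fact B** ([DS, Theorems 3.5 and A.1], with tensorization). Suppose the smallest atom of the base space is $\lambda<1/2$, and put $\alpha=(1-2\lambda)/\ln(1/\lambda-1)$. Then $\|T_\rho g\|_q\le\|g\|_2$ whenever $0<\rho\le1$ and $2\le q\le1+\rho^{-4\alpha}$.

**Partial assignments.** Let $\Sigma=\Omega\cup\{*\}$ and $\pi_t=(1-t)\mu+t\delta_*$. A sample from $\pi_t^n$ records the coalition $R_t$, marked by stars, together with the messages of the other players. Write $y\preceq y'$ if $y'$ is obtained from $y$ by replacing some entries with stars.

**Fixing the random coalition.** If $e(R)\ge0$ and $\mathbb E\,e(R_p)\le\varepsilon$, then
$$\text{some }R\text{ satisfies } e(R)\le2\varepsilon\text{ and }|R|\le2pn.\tag{2}$$
Indeed, $e(R_p)/\varepsilon+|R_p|/(pn)$ has mean at most 2.

**Reduction to boundedly many outcomes.** For the lower bounds it suffices to prove the following for all fixed $m,\eta,\varepsilon$.

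$(\star)$ *If $\Pi$ has at most $m$ outcomes and too few rounds, then $V_B(\Pi,c)\ge1-\varepsilon$ for some outcome $c$ and some $|B|\le\eta n$.*

Coin flipping is the case $m=2$. For leader election, split the players into $m=\lceil4/\eta\rceil$ groups of size at most $\eta n/2$. Use $(\star)$ with $\eta/2$ to force the leader's group, and add that group to the coalition.

## 3. One round with many outcomes

Put $K=10^6$, so that $K\ge8\cdot17^4$.

**Lemma 4.** *Let $g$ be a $\{0,1\}$-valued function on a finite product space, and let $d\ge1$ be an integer. Suppose that $\|D_{S,w}g\|_2^2\le K^{-d}$ for all $1\le|S|\le d$ and all $w$. Then $I(g)\ge\frac d2\operatorname{Var}g$.*

*Proof.* Let $u_i=L_ig^{\le d}$. We claim that $\|D_{S,w}u_i\|_2^2\le K^{-d}$ for all $S$ and $w$. This quantity vanishes if $|S\cup\{i\}|>d$. Otherwise, by (1), it is at most $\|D_{S,w}g\|_2^2$ when $i\in S$, and at most $\mathbb E_a\|D_{S\cup\{i\},(w,a)}g\|_2^2$ when $i\notin S$. This proves the claim.

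By (1) again, applying $T_{17}$ to $u_i$ multiplies the norm of each derivative by at most $17^d$. Fact A, applied to $T_{17}u_i$, gives
$$\|u_i\|_4^4\le17^{4d}K^{-d}\|u_i\|_2^2\le8^{-d}\|u_i\|_2^2 .$$
Since $g$ is Boolean, $\mathbb E|L_ig|^{4/3}\le\mathbb E|L_ig|=2\|L_ig\|_2^2$. Put $W=\sum_i\|u_i\|_2^2$. Hölder's inequality gives
$$W=\sum_i\langle u_i,L_ig\rangle\le(8^{-d}W)^{1/4}\,(2I(g))^{3/4}.$$
Hence $W\le2^{1-d}I(g)\le I(g)/d$. Levels $1,\dots,d$ contribute at most $W$ to $\operatorname{Var}g$, and the higher levels contribute at most $I(g)/d$. ∎

**Proof of Theorem 2.** For $y\in\Sigma^n$, let
$$\mathcal C(y)=\{f(x):x\in\Omega^n,\ x\preceq y\}$$
be the set of reachable values. It is nonempty, and it can only grow when stars are added. Put
$$\Lambda=\frac{4\ln m}{p},\qquad d=\Big\lceil\frac{2\Lambda}{\varepsilon}\Big\rceil,\qquad\delta=\frac1{dm}\Big(\frac p{8K}\Big)^d.$$
For $t\in[p/2,p]$, $H\subseteq[n]$ and $z\in\Sigma^H$, define
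$$M(t,H,z)=\mathbb E_{y\sim\pi_t^{[n]\setminus H}}|\mathcal C(z,y)|\in[1,m].$$
Choose $(t,H,z)$ to minimize
$$\ln M(t,H,z)+\Lambda(p-t)+\delta|H|.$$
All three terms are nonnegative, and the choice $t=p$, $H=\emptyset$ gives at most $\ln m$. Therefore $t\ge3p/4$ and $|H|\le\delta^{-1}\ln m$. Since $d\le9\ln m/(p\varepsilon)$, this is the required bound on $|H|$.

From now on we work in $(\Sigma^{[n]\setminus H},\pi_t^{[n]\setminus H})$. Let
$$g_c(y)=\mathbf 1[c\in\mathcal C(z,y)],\qquad a_c=\mathbb E g_c,\qquad M=M(t,H,z)=\sum_c a_c.$$
Each $g_c$ is increasing with respect to $\preceq$.

*Step 1: the total influence is small.* We are free to decrease $t$, so minimality gives $\partial_tM\le\Lambda M$. Differentiating the product measure,
$$\partial_ta_c=\sum_i\mathbb E\big[g_c(y^{i\to*})-\mathbb E_{a\sim\mu}\,g_c(y^{i\to a})\big].$$
Fix all coordinates other than $i$. If $g_c(y^{i\to*})=0$, then $g_c$ vanishes on this fibre. Otherwise the bracket equals the $\mu$-measure of the zeros of $g_c$ on the fibre. In both cases the bracket is at least the variance of $g_c$ on the fibre. Thus $\partial_ta_c\ge I(g_c)$, and
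$$\sum_cI(g_c)\le\Lambda M.\tag{3}$$

*Step 2: every $g_c$ is global.* Let $S\subseteq[n]\setminus H$ with $1\le|S|\le d$. For $w\in\Sigma^S$ put $M_w=M(t,H\cup S,(z,w))$. By minimality,
$$M_w\ge e^{-\delta d}M\ge M-\delta dm.$$
Also $\mathbb E_wM_w=M$. So $M_w-(M-\delta dm)$ is nonnegative and has mean $\delta dm$. The all-star assignment $*_S$ has probability at least $(p/2)^d$. It follows that, for every $w$,
$$M_{*_S}-M_w\le M_{*_S}-(M-\delta dm)\le\delta dm\,(2/p)^d=(4K)^{-d}.$$
Each function $g_c(*_S,\cdot)-g_c(w,\cdot)$ takes values in $\{0,1\}$, and the means of these functions sum over $c$ to $M_{*_S}-M_w$. Hence
$$\|g_c(*_S,\cdot)-g_c(w,\cdot)\|_2\le(4K)^{-d/2}\quad\text{for all }c,w.$$

Expanding $L_S$ writes $D_{S,w}g_c$ as a signed sum of $2^{|S|}$ averages of the functions $g_c(w',\cdot)$. The signs sum to zero, so we may subtract $g_c(*_S,\cdot)$ from every term. This gives
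$$\|D_{S,w}g_c\|_2\le2^d(4K)^{-d/2}=K^{-d/2}.$$

*Step 3: conclusion.* By Lemma 4 and (3),
$$\Lambda M\ge\frac d2\sum_ca_c(1-a_c)\ge\frac d2\,M\,(1-\max_ca_c).$$
So $a_c\ge1-\varepsilon$ for some $c$. Whenever $g_c(y)=1$, the players in $H$ and the starred players can together produce $c$. Since $t\le p$, we obtain $\mathbb E\,V_{H\cup R_p}(f,c)\ge a_c\ge1-\varepsilon$. ∎

## 4. The lower bound for unrestricted messages

We remove the last round at the cost of increasing the number of outcomes.

**Lemma 5.** *There is an absolute constant $C_1\ge \max(C,1)$ with the following property. Let $p,\varepsilon\in(0,1/2]$ and $m\ge2$, and put*
$$A=C_1\ln(1/p)/(p\varepsilon),\qquad m'=\exp(m^A).$$
*Let $\Pi$ be a $k$-round protocol with at most $m$ outcomes and $n\ge m'$ players. Then there is a $(k-1)$-round protocol $\Pi'$ with at most $m'$ outcomes such that, whenever $V_{B'}(\Pi',c')\ge1-\gamma$, there are $B$ and $c$ with*
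$$|B|\le|B'|+4pn,\qquad V_B(\Pi,c)\ge1-\gamma-2\varepsilon.$$

*Proof.* Let $h$ be the bound on $|H|$ in Theorem 2, and let $N=\lceil h/p\rceil$. For large $C_1$ we have $m2^N\le m'\le n$. Partition $[n]$ into $N$ blocks of size at most $2n/N$.

For a transcript $x$ of the first $k-1$ rounds, apply Theorem 2 to the last-round function $f_x=\Pi(x,\cdot)$. This gives a value $c_x$ and a set $H_x$. Let $U_x$ be the union of the blocks that meet $H_x$, so that $|U_x|\le2pn$. Define
$$\Pi'(x)=(c_x,U_x).$$
This protocol has at most $m2^N$ outcomes.

Fix a strategy with which $B'$ obtains $c'=(c,U)$ with probability at least $1-\gamma$. Let $X$ be the resulting random transcript, and put
$$e(R)=\mathbb E_X\big[\mathbf 1[\Pi'(X)=(c,U)]\,\big(1-V_{U\cup R}(f_X,c)\big)\big].$$
The law of $X$ does not depend on $R$, and $H_X\subseteq U$ on the indicated event. Hence $\mathbb E\,e(R_p)\le\varepsilon$.

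Choose $R$ by (2) and let $B=B'\cup U\cup R$. In the first $k-1$ rounds, $B'$ follows its strategy and $B\setminus B'$ plays honestly. In the last round, $B$ produces $c$ whenever it can. It fails with probability at most $\gamma+2\varepsilon$. ∎

**Proof of $(\star)$ for $k\le\log^*n-O(1)$.** Apply Lemma 5 $k$ times, using $p_j=\eta2^{-j}/4$ and $\varepsilon_j=\varepsilon2^{-j}/2$ the $j$th time. The successive bounds on the number of outcomes are $m_j=\exp(m_{j-1}^{A_j})$, where $1\le A_j\le D^j$ for some $D=D(\eta,\varepsilon)$.

The final protocol has no rounds, so the empty coalition forces its outcome. Hence $(\star)$ holds provided $n\ge m_k$.

It remains to bound $m_k$. Put $u_j=\ln m_j$, and take the constant $m_0\ge m$ so large that $u_0\ge\max(D,5)$. Then
$$u_j=\exp(A_ju_{j-1})\ge u_{j-1}^2\ge Du_{j-1},$$
so $u_{j-1}\ge D^j\ge A_j$. Consequently
$$u_j^3\le\exp(3u_{j-1}^2)\le2^{u_{j-1}^3}.$$
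Thus $\log^*m_k\le k+O(1)$, and $n\ge m_k$ holds whenever $k\le\log^*n-O(1)$. ∎

This proves $r_\infty(n)\ge\log^*n-O(1)$.

## 5. Forcing very unlikely events

From now on $\Omega=\{0,1\}^b$, $\mu$ is uniform, and $Q=2^b$.

The next proposition says that a random coalition, helped by a few fixed players, can force a very small set $F$. Moreover, the coalition still looks random given the point it has forced. This will let us use the same random coalition in every round.

**Proposition 6.** *Let $0<p\le1/2$ and $0<\tau\le p/2$, and let $\ell\ge1$ be an integer. Let $F\subseteq\Omega^n$ have measure at least $e^{-\ell}$. Then there is $J\subseteq[n]$ with*
$$|J|\le(Q\ell/\tau)^{O(\ln(Q/p)/p)}$$
*such that, for all increasing functions $v_x:2^{[n]}\to[0,1]$ indexed by $x\in F$,*
$$\mathbb E_{R,y}\max\{v_x(R\cup J):x\in F,\ x=y\text{ outside }R\cup J\}\ \ge\ \min_{x\in F}\mathbb E\,v_x(R_{p-2\tau})-\tau.$$
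*Here $R\sim R_{p+\tau}$ and $y\sim\mu^n$ are independent, $\max\emptyset=0$, and the implied constant is absolute.*

We need a standard sequential coupling.

**Lemma 7.** *Let $\nu$ be a distribution on a finite set $\mathcal X$ equipped with a binary relation. Call a distribution on $\mathcal X$ good if it can be coupled with $\nu$ so that the relation always holds. Let $Y$ be a random element of $\mathcal X^n$, and let $\beta_i$ be the probability that the law of $Y_i$ given all other coordinates is not good. Then $Y$ can be coupled with $Z\sim\nu^n$ so that, for every $i$, the relation fails for $(Y_i,Z_i)$ with probability at most $\beta_i$.*

*Proof.* Generate the pairs $(Y_i,Z_i)$ in order. The law of $Y_i$ given $Y_{<i}$ is a mixture of its laws given all other coordinates. Couple each good component with $\nu$ so that the relation holds, and couple each remaining component with $\nu$ arbitrarily. Given the past, both $Y_i$ and $Z_i$ then have the correct laws. The expected weight of the components that are not good is $\beta_i$. ∎

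**Proof of Proposition 6.**

*Step 1: erasure operators.* For $0<s<t<1$, obtain $Y^{(t)}\sim\pi_t^n$ from $Y^{(s)}\sim\pi_s^n$ by keeping each entry independently with probability $\kappa=(1-t)/(1-s)$ and starring it otherwise. Define
$$A_{s,t}\,g(y)=\mathbb E[g(Y^{(s)})\mid Y^{(t)}=y].$$
Norms and averages use $\pi_s$ on the domain of this operator and $\pi_t$ on its range.

The operator $A_{s,t}$ is a tensor power of a one-coordinate operator that preserves nonnegativity, constants and means. So it commutes with each $E_i$ and $L_i$. Also $A_{t,u}A_{s,t}=A_{s,u}$.

For a mean-zero function $g$ of one coordinate, conditioning also on whether the entry was kept, and using Jensen's inequality, gives $\|A_{s,t}g\|_2^2\le\kappa\|g\|_2^2$. Since $\kappa\le e^{-(t-s)}$, tensorization gives
$$\|(A_{s,t}g)^{=S}\|_2^2\le e^{-(t-s)|S|}\|g^{=S}\|_2^2,\qquad\text{and hence}\qquad I(A_{s,t}g)\le\frac{\|g\|_2^2}{t-s}.\tag{4}$$

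If $s\le p/2$ and $\rho=e^{-p/4}$, then (4) gives $\|T_{1/\rho}A_{s,p}g\|_2\le\|g\|_2$. The smallest atom of $\pi_p$ lies in $[p/Q,1/3]$, so Fact B applies with $\alpha\ge1/(3\ln(Q/p))$. As $\rho^{-4\alpha}\ge1+\alpha p$, we get
$$\|A_{s,p}g\|_q\le\|g\|_2,\qquad q:=2+\frac p{3\ln(Q/p)}\le3.\tag{5}$$

*Step 2: a nearly extremal function.* Let $\mathcal U=\{y\in\Sigma^n:x\preceq y\text{ for some }x\in F\}$. If $g$ is supported on $\mathcal U$, then so is $A_{s,t}g$.

Put $\Delta=\tau/(\ell+1)$. For $1\le j\le\ell+1$ let
$$\Gamma_j=\max\{\|A_{j\Delta,p}\,g\|_q:\ g\ge0,\ \operatorname{supp}g\subseteq\mathcal U,\ \|g\|_2=1\}.$$
By (5), $\Gamma_j\le1$. The normalized indicator of $\mathcal U$ shows that $\Gamma_1\ge\pi_\Delta^n(\mathcal U)^{1/2}\ge e^{-\ell/2}$. Hence $\Gamma_{j+1}\le2\Gamma_j$ for some $j\le\ell$.

Let $g_0$ attain $\Gamma_j$, and put
$$s=(j+1)\Delta\le\tau,\qquad g=A_{j\Delta,s}\,g_0,\qquad h=A_{s,p}\,g.$$
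Then $\|h\|_q=\Gamma_j$, and $I(g)\le1/\Delta$ by (4).

The positive part $(L_ig)_+$ is at most $g$, so it is supported on $\mathcal U$. Moreover $(L_ih)_+\le A_{s,p}(L_ig)_+$. The definition of $\Gamma_{j+1}$ therefore gives
$$\|(L_ih)_+\|_q\le\Gamma_{j+1}\|L_ig\|_2\le2\|h\|_q\|L_ig\|_2.\tag{6}$$

*Step 3: $h$ is nearly constant on most fibres.* Let $\omega$ be the probability measure proportional to $h^q\pi_p^n$. Let $o_i(y)$ be the maximum of $|L_ih|$ on the fibre through $y$ in direction $i$. Call $y$ *$i$-rough* if $o_i(y)>\frac\tau6E_ih(y)$. This depends only on the fibre.

On each fibre, the positive and negative parts of $L_ih$ have equal means. So $o_i\le(Q/p)E_i(L_ih)_+$. At an $i$-rough point, $h\le E_ih+o_i\le12o_i/\tau$. By Jensen's inequality and (6),
$$\omega(i\text{-rough})\le\Big(\frac{24Q}{\tau p}\Big)^3\|L_ig\|_2^q.$$
Define $\zeta$ and $J$ by
$$\zeta^{q-2}=\frac{\tau\Delta}2\Big(\frac{\tau p}{24Q}\Big)^3,\qquad J=\{i:\|L_ig\|_2>\zeta\}.$$
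Since $I(g)\le1/\Delta$, we have $|J|\le1/(\Delta\zeta^2)$, which is the required bound. For the same reason,
$$\sum_{i\notin J}\omega(i\text{-rough})\le\tau/2.\tag{7}$$
If $y,y'$ lie on a fibre that is not rough and has positive $\omega$-measure, then
$$h(y')^r\ge\Big(\frac{1-\tau/6}{1+\tau/6}\Big)^3h(y)^r\ge(1-\tau)h(y)^r\qquad(0\le r\le3).\tag{8}$$

*Step 4: two couplings.* Let $(W,Y)$ have the law proportional to
$$g(w)\,h(y)^{q-1}\Pr[Y^{(s)}=w,\ Y^{(p)}=y].$$
Then $Y\sim\omega$, $W\preceq Y$ and $W\in\mathcal U$. Choose $X\in F$ with $X\preceq W$, as a function of $W$ alone. Write $\operatorname{st}(y)$ for the set of starred positions of $y$.

First, condition on all coordinates of $Y$ other than $i$, and suppose the fibre is not rough. By (8), each $a\in\Omega$ has conditional probability at least $(1-\tau)(1-p)/Q\ge\pi_{p+\tau}(a)$. A law with this property can be turned into $\pi_{p+\tau}$ by randomly adding stars. By Lemma 7 and (7), there is $Z\sim\pi_{p+\tau}^n$ such that, with probability at least $1-\tau/2$,
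$$Y_i\preceq Z_i\quad\text{for all }i\notin J.\tag{9}$$

Second, condition on $W=w$. Then $Y$ is determined by $\operatorname{st}(Y)$. If $w_i=*$, then $Y_i=*$. Otherwise put $\xi=(p-s)/(1-s)\ge p-\tau$. Given the other coordinates of $Y$, the probability that $Y_i=*$ is
$$\frac{\xi\,h(Y^{i\to*})^{q-1}}{\xi\,h(Y^{i\to*})^{q-1}+(1-\xi)\,h(Y^{i\to w_i})^{q-1}}.$$
By (8), this is at least $(1-\tau)\xi\ge p-2\tau$ unless $Y$ is $i$-rough.

Apply Lemma 7 to the star indicators, separately for each $w$, and average over $w$ using (7). We obtain a set $R'\sim R_{p-2\tau}$, *independent of $W$*, such that with probability at least $1-\tau/2$,
$$R'\subseteq\operatorname{st}(Y)\cup J.\tag{10}$$

Realize both couplings on one probability space. When (9) and (10) hold, $X$ agrees with $Z$ outside $\operatorname{st}(Z)\cup J$, and $R'\subseteq\operatorname{st}(Z)\cup J$. So the left side of the proposition is at least $\mathbb E\,v_X(R')-\tau$. Since $R'$ is independent of $X$, the proposition follows. ∎

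**Proof of Theorem 3.** Take $b=1$, $p=\eta/4$, $\tau=n^{-a}$, $\ell=\lceil n^a\rceil$ and $v_x\equiv1$. For small $a=a(\eta)$ and large $n$ we have $|J|\le\sqrt n$. By (2), some coalition of size at most $2(p+\tau)n+\sqrt n\le\eta n$ fails with probability at most $2\tau$. ∎

## 6. The lower bound for $b$-bit messages

Constants in this section depend on $m,\eta,\varepsilon$. We prove $(\star)$ for $k$-round $b$-bit protocols whenever $n$ is large and
$$(C_2b)^{k+1}\le\frac{\ln n}{2\ln\ln n},\tag{11}$$
where $C_2\ge e$ is a large constant. Note that (11) implies $k\le\ln\ln n$. We may assume $k\ge1$. Put
$$\tau=\frac{\min(\eta/24,\ \varepsilon/2)}k,\qquad p_j=\frac\eta8+3j\tau\le\frac\eta4\quad(0\le j\le k).$$

**Claim.** *There are integers $h_j\ge1$, with $h_0=1$ and*
$$\ln h_{j+1}\le O(b)\,(\ln h_j+b+\ln\ln n),$$
*such that every $j$-round $b$-bit protocol $\Pi$ with at most $m$ outcomes has an outcome $c$ and a set $H$ satisfying*
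$$|H|\le h_j,\qquad\mathbb E\,V_{H\cup R_{p_j}}(\Pi,c)\ge1-j\tau.$$

*Proof.* The case $j=0$ is trivial. Let $\Pi$ have $j+1$ rounds. For each vector $x$ of first-round messages, apply the induction hypothesis to the remaining protocol $\Pi_x$. This gives a pair $(c_x,H_x)$.

There are at most $m(n+1)^{h_j}$ possible pairs. So one pair $(c,H)$ occurs for all $x$ in a set $F$ of measure at least $e^{-\ell}$, where $\ell=\lceil\ln m+h_j\ln(n+1)\rceil$.

Apply Proposition 6 to $F$ with $p=p_j+2\tau$ and $v_x(R)=V_{H\cup R}(\Pi_x,c)$. The coalition $H\cup J\cup R$ may use $J\cup R$ in the first round to select the best available $x\in F$, and then play optimally. Hence
$$\mathbb E\,V_{H\cup J\cup R_{p_{j+1}}}(\Pi,c)\ge\min_{x\in F}\mathbb E\,v_x(R_{p_j})-\tau\ge1-(j+1)\tau.$$
Finally, $|H\cup J|\le h_j+(Q\ell/\tau)^{O(b)}$, which gives the stated recurrence. ∎

The quantity $\ln h_j+b+\ln\ln n$ grows by a factor $O(b)$ at each step. So $\ln h_k\le(C_2b)^{k+1}\ln\ln n$, and (11) gives $h_k\le\sqrt n$. By (2), some coalition of size at most $\eta n/2+\sqrt n\le\eta n$ forces $c$ with probability at least $1-2k\tau\ge1-\varepsilon$. This proves $(\star)$.

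We conclude that
$$r_b(n)+1\ge(1-o(1))\frac{\ln\ln n}{\ln(C_2b)}.$$
Together with $r_b(n)\ge r_\infty(n)\ge\log^*n-O(1)$, this proves the lower bounds in Theorem 1.

## 7. Matching protocols

Fix $\eta<\eta'<1/2$, and put $\theta=\log_2\frac1{1-\eta'}<1$. In the next two lemmas, $n$ is large in terms of $\eta'$, and $1\le b\le\frac12\log_2n$.

**Lemma 8.** *There is $F\subseteq\Omega^n$ with $\mu^n(F)\ge\exp(-O(n^{\theta/b}\ln n))$ such that every coalition of at most $\eta'n$ players forces the input into $F$ with probability at most $n^{-2}$.*

*Proof.* Put
$$w=\lceil\log_Q(6n)\rceil,\qquad N=\lceil8Q^w(1-\eta')^{-w}\ln n\rceil.$$
A random *clause* consists of $w$ independent uniform pairs $(i_1,a_1),\dots,(i_w,a_w)\in[n]\times\Omega$. A point $x$ *violates* it if $x_{i_l}=a_l$ for all $l$. Take $N$ independent clauses, and let $F$ be the set of points that violate none of them. Then
$$\mathbb E\,\mu^n(F)=(1-Q^{-w})^N\ge e^{-\ell},\qquad\ell:=2NQ^{-w}=O(n^{\theta/b}\ln n).$$
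In particular, $\ell\le n$ for large $n$.

Fix $B$ with $|B|\le\eta'n$, and let $G=[n]\setminus B$. Call a clause *internal* if all its indices lie in $G$. Let $\phi_B$ be the fraction of points in $\Omega^G$ that violate no internal clause. The coalition $B$ forces $F$ with probability at most $\phi_B$.

We bound the $n$th moment of $\phi_B$. Take independent uniform points $x^1,\dots,x^n\in\Omega^G$. Given these points, let $\kappa$ be the probability that one random clause is internal and is violated by some $x^j$. Then
$$\mathbb E\,\phi_B^n=\mathbb E(1-\kappa)^N\le\mathbb E\,e^{-N\kappa}.$$

Call $x^j$ *new* if it agrees with each earlier point in at most $(1+1/w)|G|/Q$ coordinates. By Chernoff's bound and $Q\le\sqrt n$, the probability that $x^j$ is not new, given the earlier points, is at most
$$n\exp\big(-|G|/(3w^2Q)\big)\le n^{-4}.$$

Suppose $x^j$ is new. A random internal clause violated by $x^j$ is also violated by some earlier point with probability at most $n((1+1/w)/Q)^w\le e/6<1/2$. So $x^j$ adds at least $\frac12(1-\eta')^wQ^{-w}$ to $\kappa$, and hence at least $4\ln n$ to $N\kappa$. Exposing the points in order gives
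$$\mathbb E\,\phi_B^n\le(2n^{-4})^n.$$

By Markov's inequality and a union bound, the probability that $\phi_B>n^{-2}$ for some $B$ is at most $(4n^{-2})^n\le e^{-\ell}/2$. Since $\mu^n(F)\le1$, some choice of clauses has $\phi_B\le n^{-2}$ for all $B$ and also $\mu^n(F)\ge e^{-\ell}/2$. ∎

**Lemma 9.** *There is a one-round $b$-bit protocol that selects a committee of a fixed size $s=O(n^{\theta/b}\ln^3n)$ with the following property. If a fraction $\beta\le\eta'$ of the players is corrupt, then with probability at least $1-1/n$ the corrupt fraction of the committee is at most $\beta+1/\ln n$.*

*Proof.* Take $F$ from Lemma 8 and regard $\Omega^n$ as the group $\mathbb F_2^{bn}$. Every translate of $F$ also satisfies Lemma 8.

Let $M=\lceil bn/\mu^n(F)\rceil$. A family of $M$ random translates leaves at most $2^{bn}e^{-bn}<1$ points uncovered in expectation. So we can fix translates $F_1,\dots,F_M$ that cover $\Omega^n$.

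Put $s=\lceil\ln(2M)\ln^2n\rceil$, which is less than $n$. Choose independent uniform $s$-subsets $S_1,\dots,S_M$ of $[n]$. Call $j$ *bad for $B$* if
$$|S_j\cap B|/s>|B|/n+1/\ln n.$$
By Hoeffding's inequality for sampling without replacement, this has probability at most $(2M)^{-2}$. So the probability that some $B$ has $n$ bad indices is at most $2^nM^n(2M)^{-2n}<1$. Fix the sets $S_j$ so that no $B$ has $n$ bad indices.

On messages $x$, the protocol selects $S_j$ for the least $j$ with $x\in F_j$. A coalition obtains each particular index with probability at most $n^{-2}$. It therefore obtains a bad index with probability at most $1/n$. ∎

**The protocol.** Let $n_*$ be a large constant depending on $\eta$ and $\eta'$. Start with all $n_1=n$ players. While the current committee has size $n_j>n_*$, apply Lemma 9 to it, using $b_j=\min(b,\lfloor\frac12\log_2n_j\rfloor)$ bits of each member's message.

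*Number of rounds.* Put $u_j=\ln n_j$ and $\theta'=(1+\theta)/2$. If $b_j<b$, then $u_j/b_j=O(1)$. So in all cases, for a constant $C_3=C_3(\theta)$ and large $n_*$,
$$u_{j+1}\le\frac{\theta u_j}b+4\ln u_j\le\max\Big\{\frac{\theta'u_j}b,\ C_3\ln u_j\Big\}\le\theta'u_j.$$
The first term attains the maximum in at most $1+\ln\ln n/\ln(b/\theta')$ steps. The second attains it in at most $\log^*n+O(1)$ steps, since that many iterations of $u\mapsto C_3\ln u$ bring $\ln n$ down to a constant. The number of rounds is therefore at most
$$\log^*n+\frac{\ln\ln n}{\ln(b/\theta')}+O(1).\tag{12}$$

*Resilience.* Summing over the steps performed, for large $n_*$ we have
$$\sum_j\frac1{n_j}\le\sum_j\frac1{u_j}\le\frac1{(1-\theta')\ln n_*}\le\eta'-\eta<\frac12.$$
So with probability at least $1/2$, every committee has corrupt fraction at most $\eta'$. In that case the final committee has at most $n_*$ members and a strict honest majority.

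Each member of the final committee now votes for a member by sending $\lceil\log_2n_*\rceil$ random bits, read modulo the committee size. This takes $O(1)$ rounds. A member who receives a strict majority of the votes becomes the leader. If there is none, the first member becomes the leader.

With probability at least $(2n_*)^{-n_*}$, all honest members vote for the same honest member. So the leader is honest with probability at least $\varepsilon_1=\frac12(2n_*)^{-n_*}$.

To flip a coin, the leader broadcasts one more bit. Each outcome then has probability at least $\varepsilon_1/2$, whatever the coalition does. Both protocols are therefore $(\eta,\varepsilon_0)$-resilient with $\varepsilon_0=\varepsilon_1/4$.

Since $\ln(b/\theta')=\Theta(\log2b)$, the bound (12) gives the upper bound on $r_b(n)$. Taking $b=\lceil\log_2n\rceil$ recovers $r_\infty(n)\le\log^*n+O(1)$. This completes the proof of Theorem 1. ∎
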